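\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\vph}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{The Gauduchon conjecture on log terminal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Gauduchon metrics with prescribed Chern--Ricci form and prescribed Aeppli class on compact log terminal varieties of dimension at least three. This extends the theorem of Sz\'ekelyhidi--Tosatti--Weinkove to singular spaces. We also show that the Chern--Ricci flat solutions of their equation converge along conifold degenerations.
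\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a compact complex manifold of dimension $n$. A hermitian metric $\om$ is \emph{Gauduchon} if $\ddc\om^{n-1}=0$, and every conformal class contains such a metric \cite{Gau77}. In 1984, Gauduchon \cite{Gau84} conjectured that each representative of $c_1^{BC}(X)$ is the Chern--Ricci form of a Gauduchon metric. The aim of this article is to prove this statement when $X$ has log terminal singularities.

On manifolds, the conjecture was solved by Sz\'ekelyhidi--Tosatti--Weinkove \cite{STW}. Given a Gauduchon metric $\om_G$, a volume form $\mu$ and a background metric $\beta$, they found a function $\vph$ and a constant $c>0$ with
\begin{equation}\tag{G}\label{G}
\tom^{n-1}=\om_G^{n-1}+D_\beta\vph>0,\qquad \tom^n=c\mu,
\end{equation}
where
\[
D_\beta\vph:=\Rea\, i\pl(\db\vph\wedge\beta^{n-2})
=\ddc\vph\wedge\beta^{n-2}+\Rea(i\pl\vph\wedge\db\beta^{n-2}).
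\]
This equation was proposed in \cite{Pop,TW19}, after work of Fu--Wang--Wu \cite{FWW}. For $n=2$ it is the complex Monge--Amp\`ere equation. We assume throughout that $n\geq3$.

The other two basic theorems of Calabi--Yau type have singular versions. Yau's theorem \cite{Yau} was extended to log terminal varieties by Eyssidieux--Guedj--Zeriahi \cite{EGZ}. The hermitian theorem of Tosatti--Weinkove \cite{TW10} was extended by Guedj--Lu \cite{GL}, and Pan \cite{Pan23} made their estimates uniform in families. These hermitian metrics, however, are not Gauduchon in general. In another direction, bounded Gauduchon metrics were constructed by Pan \cite{Pan22} on smoothable varieties, and recently by Chen--Zhang \cite{CZ} on all compact varieties, but their Ricci form cannot be prescribed. Giusti--Spotti \cite{GS} glued Chern--Ricci flat balanced metrics on small resolutions of nodal K\"ahler threefolds. To our knowledge, \eqref{G} had not been solved even on a general nodal threefold.

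\subsection*{Singular Gauduchon conjecture}
On a log terminal variety, the smooth representatives of $c_1^{BC}(X)$ are the Ricci forms of the adapted measures $\mu_h$, where $h$ is a smooth metric on $K_X$ (see Section~\ref{sec:prel}).

\begin{bigthm}\label{A}
Let $X$ be a compact normal variety of dimension $n\geq 3$ with log terminal singularities. Let $\om_G$ be a bounded Gauduchon metric and $\mu_h$ an adapted measure. Then there is a smooth Gauduchon metric $\tom$ on $X^\reg$ such that
\begin{enumerate}
\item $\tom^n=c\mu_h$ for a constant $c>0$, so that $\operatorname{Ric}(\tom)=\operatorname{Ric}(\mu_h)$;
\item $\tom^{n-1}$ has finite mass, and $\tom^{n-1}=\om_G^{n-1}+\pl\gamma+\overline{\pl\gamma}$ on $X$ for some current $\gamma$.
\end{enumerate}
\end{bigthm}

The singularities need not be isolated, and there is no K\"ahler or smoothability hypothesis. The identity in (2) even holds on a resolution of $X$. Together with \cite{CZ}, the theorem shows that \emph{every compact log terminal variety of dimension at least three with $c_1^{BC}(X)=0$ carries a Chern--Ricci flat Gauduchon metric}. The metric $\tom$ solves \eqref{G} for an explicit background $\beta$, and is the only solution in its growth class (Theorem~\ref{precise}). As on manifolds, it depends on $\beta$.

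\subsection*{Uniform $L^\infty$-estimate}
Let $\mathcal X\to\mathbb D$ be a smoothing of a compact normal variety $X_0$ with isolated singularities. Let $\om$ be a hermitian metric on $\mathcal X$ and $\om_t=\om|_{X_t}$. For $t\ne0$, let $\om_{G,t}^{n-1}=\rho_t\om_t^{n-1}$ define the conformal Gauduchon metric with $\int\rho_t\om_t^n=1$. By \cite[Theorem A]{Pan22}, $C^{-1}\leq\rho_t\leq C$ for small $t$.

\begin{bigthm}\label{B}
Let $f_t>0$ be smooth functions on $X_t$ with $\int f_t\om_t^n\geq c_f>0$ and $\|f_t\|_{L^p(\om_t^n)}\leq C_f$ for some $p>n-1$. Then the solutions of \eqref{G} with data $(\om_G,\beta,\mu)=(\om_{G,t},\om_t,f_t\om_t^n)$ satisfy
\[
c_t+c_t^{-1}+\operatorname{osc}_{X_t}\vph_t\leq C
\]
for all small $t\neq0$.
\end{bigthm}

\subsection*{Conifold transitions}
Canonical densities satisfy these bounds when the singularities are nodes. This covers the non-K\"ahler threefolds obtained by conifold transitions.

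\begin{bigthm}\label{C}
Assume that $X_0$ has only ordinary double points and that $K_{\mathcal X/\mathbb D}$ is trivialized by a section $\Upsilon$. Put $\mu_t=i^{n^2}\Upsilon_t\wedge\overline{\Upsilon_t}$. Then, as $t\to0$, the Chern--Ricci flat Gauduchon metrics $\tom_t$ solving \eqref{G} with data $(\om_{G,t},\om_t,\mu_t)$ converge smoothly on compact subsets of $X_0^\reg$. The limit is the unique smooth solution of the limiting equation on $X_0^\reg$ with bounded potential.
\end{bigthm}

The $L^\infty$-estimates use the scheme of \cite{GL,Pan23}: a sup-$L^1$ comparison, uniformly bounded subsolutions, and a domination principle. We obtain the subsolutions of \eqref{G} from Pan's uniform Monge--Amp\`ere estimate. On a fixed manifold, auxiliary Monge--Amp\`ere equations were used for related purposes in \cite{GP,KLW}.

The main new difficulty is smoothness on $X^\reg$. Tsuji's trick \cite{Tsu} inserts a logarithmic weight in the Laplacian estimate, but the first order term of \eqref{G} then produces an unbounded error. We let $\beta$ vanish to high order along the exceptional divisor. After a change of unknown this creates a zeroth order term which absorbs the error. It has the right sign because the singular set has codimension at least two.

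\subsection*{Structure of the article}
\begin{itemize}
\item Section~\ref{sec:prel} fixes notation and states the results that we quote.
\item Section~\ref{sec:infty} constructs subsolutions and proves Theorem~\ref{B}.
\item Section~\ref{sec:weight} establishes a weighted second order estimate.
\item Section~\ref{sec:klt} proves Theorem~\ref{A}.
\item Section~\ref{sec:conifold} proves Theorem~\ref{C}.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

\subsection{Metrics and measures on singular spaces}
We write $\ddc=i\pl\db$. Varieties are reduced and irreducible. A hermitian metric $\om$ on a variety is locally the restriction of a hermitian metric of $\mathbb C^N$. In particular $|d\om|_\om$ is locally bounded. A \emph{bounded Gauduchon metric} is a Gauduchon metric on $X^\reg$ with $\om_G^{n-1}=\rho\,\om^{n-1}$, where $\om$ is hermitian on $X$ and $\rho$ is smooth, positive and bounded.

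If $s$ is a local generator of $rK_X$ and $h$ is a smooth metric on $K_X$, the \emph{adapted measure} is $\mu_h=(i^{rn^2}s\wedge\bar s)^{1/r}|s|_h^{-2/r}$. On a log resolution with exceptional divisors $E_k=\{s_k=0\}$, it equals $\prod|s_k|^{2d_k}$ times a smooth volume form. The variety is \emph{log terminal} if all $d_k>-1$.

\subsection{Forms of bidegree $(n-1,n-1)$}
Fix a hermitian metric $\alpha$. For a real $(n-1,n-1)$-form $\Theta$ and a complex tangent hyperplane $H$, set
\[
\Theta(H):=(n-1)\,\Theta|_H/\alpha^{n-1}|_H .
\]
Then $\Theta>0$ if and only if $\Theta(H)>0$ for all $H$, and we often regard $\Theta$ as a function of $H$. The form $I:=\alpha^{n-1}/(n-1)$ is the function $1$. We denote by $|\pl u|_H$ the norm of the restriction of $\pl u$ to $H$.

There is a unique real $(1,1)$-form $g$ with $\Theta=g\wedge\alpha^{n-2}$, and $\Theta(H)=\tr_Hg$. Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $g$, and $H_k$ the hyperplanes orthogonal to the vectors of a unitary eigenbasis. Put
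\[
\mu_k:=\Theta(H_k)=\sum_{l\neq k}\lambda_l,\qquad \det\Theta:=\mu_1\cdots\mu_n .
\]
On positive forms, $\det^{1/n}$ is increasing and concave. Moreover
\begin{equation}\label{det}
\det(\tom^{n-1})=(n-1)^n(\tom^n/\alpha^n)^{n-1},\qquad
\det(g\wedge\alpha^{n-2})\geq g^n/\alpha^n\quad\text{if }g>0 .
\end{equation}

We consider operators $Du=\ddc u\wedge\alpha^{n-2}+\Rea(i\pl u\wedge\sigma)$, where $\sigma$ is an $(n-2,n-1)$-form. Restricting to $H$ gives, for any smooth $G:\mathbb R\to\mathbb R$,
\begin{equation}\label{chain}
|Du(H)-\tr_H\ddc u|\leq C_n|\sigma||\pl u|_H,\qquad
D(G(u))=G'Du+G''|\pl u|_H^2 .
\end{equation}
Our \emph{domination principle} is the remark that $Du\geq Du'$ at a local minimum of $u-u'$.

\subsection{Known results}
\begin{description}
\item[(MA)] Let $(Z,\beta)$ be a fixed compact hermitian manifold, or a fibre $(X_t,\om_t)$ with $t\ne0$ small. Let $q>1$, and let $f\geq1$ be smooth with $\|f\|_{L^q}\leq A$. The equation $(\beta+\ddc\phi)^n=cf\beta^n$, $\sup\phi=0$, has a smooth solution with $\beta+\ddc\phi>0$ \cite{TW10}. One has $c^{-1}+\|\phi\|_\infty\leq C$, where $C$ depends on $q,A$ but not on $f$ or $t$ \cite[Theorem A and Proposition B]{Pan23}.

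\item[(H)] Let $L$ be a smooth linear elliptic operator of second order on a connected manifold. Consider functions $u$ such that $u$ and $-Lu$ are locally uniformly bounded above, and whose maxima over a fixed compact set are bounded below. Then they are bounded in $L^1_{\rm loc}$. This is the weak Harnack inequality \cite[Theorem 8.18]{GT} along chains of balls. It is uniform under small smooth perturbations of $L$.

\item[(L)] Let $u$ be bounded and Lipschitz on $\mathbb C^n$. If the sum of the $n-1$ smallest eigenvalues of $\ddc u$ is zero in the viscosity sense, then $u$ is constant (\cite{TW17}, \cite[Theorem 20]{Sze}).

\item[(EK)] Suppose that $\chi+Du-uB>0$ has determinant $e^F$ on a ball, where $u$ is smooth and $\alpha^{\pm1},\sigma,\chi,B,F$ are bounded in $C^\infty$. Then bounds on $|u|$ and $|\ddc u|$ give interior bounds on all derivatives of $u$. Indeed the terms of lower order are then bounded in a H\"older norm, so the $C^{2,\gamma}$-estimate of \cite{TWWY} and Schauder theory apply.
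\end{description}

Finally, \eqref{G} is solvable on a compact manifold for every hermitian $\beta$. This is \cite[Theorem 1.4]{STW} when $\beta$ is Gauduchon. The continuity method works in general: the estimates of \cite[Theorem 2.2]{STW} do not use that hypothesis, $c$ is bounded by the maximum principle, and openness follows from the strong maximum principle and the Fredholm alternative.

\section{Uniform $L^\infty$-estimate}\label{sec:infty}

\subsection{Subsolutions}
\begin{lem}\label{sub}
Let $(Z,\beta)$ be as in {\rm(MA)}. Let $0\leq\xi\leq1$ be a fixed smooth function, with $\xi\equiv1$ in the case of a family. For $q>1$ and $\vep>0$ there is $\vep'>0$, independent of $t$, with the following property. If $g\geq0$ is smooth and $\|g\|_{L^q}\leq\vep'$, there is a smooth $0\leq\psi\leq1$, supported in $\operatorname{supp}\xi$, such that
\[
\vep\beta^{n-1}+D_\beta\psi>0\ \text{ on }Z,\qquad
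\det(\vep\beta^{n-1}+D_\beta\psi)>g\ \text{ on }\{\xi=1\}.
\]
\end{lem}

\begin{proof}
Apply (MA) to $f=1+g/\vep'$. The bounds on $c^{-1}$ and $\phi$ do not depend on $\vep'$. By \eqref{chain},
\[
D_\beta(\xi^2e^\phi)\geq e^\phi\big(\xi^2\tr_H\ddc\phi+\xi^2|\pl\phi|_H^2-C\xi|\pl\phi|_H-C\big)
\geq e^{-C}\xi^2\tr_H(\beta+\ddc\phi)-C'.
\]
Take $\psi=s\xi^2e^\phi$ with $0<s\leq1$ and $sC'<\vep$. Where $\xi=1$, the determinant is at least $(se^{-C})^nc(1+g/\vep')$ by \eqref{det}. This exceeds $g$ if $\vep'$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Normalize $\max\vph_t=0$. We identify compact subsets of $X_0^\reg$ with subsets of $X_t$ by smooth trivializations. Near each singular point, embed $\mathcal X$ in $\math 
C^N$ with coordinates $z$ centred at that point. Lelong's monotonicity formula gives
\begin{equation}\label{vol}
\operatorname{Vol}(X_t\cap\{|z|<r\})\leq Cr^{2n}.
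\end{equation}

\smallskip\noindent\textbf{Step 1: Sup-$L^1$ comparison.}
By \eqref{chain}, there are $A,r_0$ with $A\,D_{\om_t}|z|^2\geq\rho_t\om_t^{n-1}$ on $\{|z|<r_0\}$. Since $\tom_t>0$, the function $\vph_t+A|z|^2$ has no local maximum there. So the maximum of $\vph_t$ outside these balls is at least $-Ar_0^2$. We apply (H) to the inequality $\tom_t^{n-1}\wedge\om_t>0$ and find that $\vph_t$ is bounded in $L^1$ on each compact subset of $X_0^\reg$. With \eqref{vol}, this makes $\operatorname{Vol}\{\vph_t\leq-M\}$ as small as we wish for $M$ large and $t$ small.

\smallskip\noindent\textbf{Step 2: Bounds for $c_t$.}
By \eqref{vol} and H\"older's inequality, there is a fixed cut-off $\xi$, vanishing near the singular points, with $\int\xi f_t\om_t^n\geq c_f/2$. Interpolation with the $L^p$-bound gives $\int\xi f_t^{(n-1)/n}\om_t^n\geq C^{-1}$. The arithmetic-geometric mean inequality, integration by parts and Step~1 yield
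\begin{equation}\label{cup}
\int\xi\,(c_tf_t)^{\frac{n-1}n}\om_t^n\leq\int\xi\,\tom_t^{n-1}\wedge\om_t
\leq C+C\int_{\operatorname{supp}\xi}|\vph_t|\,\om_t^n\leq C .
\end{equation}
Hence $c_t\leq C$. Now fix $1<q<p/(n-1)$ and $\vep\leq\inf\rho_t$. Apply Lemma~\ref{sub} to $g=C^{-1}f_t^{n-1}$, with $C$ large. At a minimum of $\vph_t-\psi$, domination gives $(n-1)^nc_t^{n-1}>C^{-1}$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
By Step~1 and H\"older's inequality, for a uniform $M$ there is a smooth $g\geq0$ with $\|g\|_{L^q}\leq\vep'$ and $g\geq\det(\tom_t^{n-1})$ on $\{\vph_t\leq-M\}$. Let $\psi$ be given by Lemma~\ref{sub}. By domination, $\vph_t-\psi$ does not attain its minimum on that set. Therefore $\vph_t\geq-M-1$.\qed

\subsection{Uniqueness}
\begin{lem}\label{uniq}
On a connected manifold, write $\Theta(\vph)=\om_G^{n-1}+D_\beta\vph$. Let $\vph,\vph'$ be smooth, with $\Theta(\vph),\Theta(\vph')$ positive of determinants $ce^F,c'e^F$. Suppose that a smooth function $b$ satisfies, at infinity,
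\[
\Theta(b)>0,\quad e^{-F}\det\Theta(b)\to\infty,\quad b\to-\infty,\quad |\vph|+|\vph'|=o(|b|).
\]
Then $c=c'$ and $\vph-\vph'$ is constant.
\end{lem}

\begin{proof}
Assume $c\leq c'$ and set $\vph_\vep=(1-\vep)\vph'+\vep b$, where $0<\vep<1$. By concavity, $\det\Theta(\vph_\vep)>ce^F$ outside a compact set $K$ independent of $\vep$. The function $\vph-\vph_\vep$ tends to $+\infty$, and by domination it attains its minimum on $K$. Letting $\vep\to0$, so does $\vph-\vph'$. The inequality $\log\det\Theta(\vph)\leq\log\det\Theta(\vph')$ makes $\vph-\vph'$ a supersolution of a linear elliptic equation without zeroth order term. The strong maximum principle concludes.
\end{proof}

\section{Weighted second order estimate}\label{sec:weight}

Let $(Y,\alpha)$ be a compact hermitian orbifold, and let $D$ be as in Section~\ref{sec:prel}. We work in uniformizing charts of definite size in which $\alpha^{\pm1}$ and $\sigma$ are bounded in $C^3$. A constant is \emph{geometric} if it depends only on $n$ and on these bounds. Let $u$ be a smooth solution of
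\begin{equation}\label{eq}
\Theta:=\chi+Du-uB>0,\qquad\det\Theta=e^F ,
\end{equation}
where $\chi,B$ are smooth real $(n-1,n-1)$-forms. For a function $\Xi$ of the hyperplane, set $\av\Xi:=\sum_k\mu_k^{-1}\Xi(H_k)$, where $\mu_k$ and $H_k$ belong to $\Theta$. Note that $\av\Theta=n$.

\begin{thm}\label{W}
There is a geometric constant $C_0$ with the following property. Let $V\leq0$, $0<m\leq1$ and $\psi$ be smooth functions, $a$ a real function, and $C_1\geq1$. Set $V'=V+\log m$ and $R=C_1e^{-V/20}$. Assume that at every point:
\begin{enumerate}
\item[(W1)] $m|u|\leq C_1$, and $R$ bounds $m^{-1}$, $e^F$, $|\pl V|$, $|\pl V'|$, $|\chi|$, $|B|$ and the first and second derivatives of $\chi,B,F$;
\item[(W2)] $|\psi|\leq C_1$, $|a|\leq C_1m$ and $|\pl\psi-a\pl u|\leq R$;
\item[(W3)] $\av{DV'+2B-C_0|\sigma||\pl V'|_H}\geq-C_1\av1$;
\item[(W4)] $\av{D(V+\psi)+B-C_0|\sigma||\pl(V+\psi)|_H}\geq C_0\av1+(R^{-1}+a^2/C_1)\av{|\pl u|_H^2}-C_1$.
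\end{enumerate}
Then $e^V(m|\pl u|^2+|\ddc u|)\leq C$, where $C$ depends only on $C_1$ and on geometric constants.
\end{thm}

The test function is a weighted version of those in \cite{HMW,STW}, and the last step is the blow-up method of \cite{DK}. As in \cite{STW}, the skew-symmetry of the first order term is essential.

\begin{proof}
Constants $C$ and implied constants are geometric, whereas $C'$ may depend on $C_1$.

\smallskip\noindent\textbf{Step 0: Setting.}
Let $W=e^{V'}|\pl u|^2$ and $K=\max(K_0,\max W)$. Consider
\[
Q=\log\lambda_1+V+\psi+\phi,\qquad \phi=-\eta\log(2K-W).
\]
The constant $0<\eta\leq1/6$ will be fixed in Step~1, and large constants $\Lambda,K_0$ at the end of Step~3. We claim that $e^V\lambda_1\leq\Lambda K$ at a maximum point $x$ of $Q$. Suppose not.

Put $\Gamma=Ke^{-V'(x)}$. Since $K_0$ is large, we may increase $R$ at $x$ to $R:=\Gamma^{1/20}\geq K_0^{1/20}$. At $x$ we then have
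\[
|u|\leq R^2,\qquad|\pl u|\leq R^{10},\qquad\lambda_1\geq\Lambda m\Gamma\geq R^{19}.
\]
Write $\Theta=g\wedge\alpha^{n-2}$ and $g=\ddc u+Z$. The form $Z$ is the sum of a term linear in $du$, whose coefficients are linear in $\sigma$, and a term linear in $\chi-uB$. Thus $Z=O(|\sigma||\pl u|+R^3)$.

Choose coordinates centred at $x$ in which $\alpha_{k\bar l}=\delta_{kl}$ and $g_{k\bar l}=\lambda_k\delta_{kl}$ at $x$. The substitution $z^l\mapsto z^l+\frac12c^l_{pk}z^pz^k$, with $c^l_{1k}=c^l_{k1}=-\pl_1\alpha_{k\bar l}(x)$, also achieves
\begin{equation}\label{coord}
\pl_1\alpha_{k\bar l}(x)=\pl_{\bar1}\alpha_{k\bar l}(x)=0\quad\text{for all }k,l.
\end{equation}
Subscripts on functions denote ordinary derivatives. Replacing $\lambda_1$ by $g_{1\bar1}/\alpha_{1\bar1}\leq\lambda_1$ makes $Q$ smooth near $x$, with the same maximum.

Set $\tau=\av1$ and $\tau_p=\sum_{k\neq p}\mu_k^{-1}$. Then $\tau_p\leq\tau$ for all $p$, and $\tau_p\geq\tau/n$ for $p\geq2$. Since $\mu_1>0$, we have $|\lambda_p|\leq n\lambda_1$ and $\mu_n\geq\lambda_1/2$. Hence $\tau\geq\mu_1^{-1}\geq(\lambda_1/2R)^{1/(n-1)}\geq C_1$ if $K_0$ is large. At $x$, the operator $Lf:=\av{Df}$, extended complex linearly, has the form
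\[
Lf=\sum_p(\tau_pf_{p\bar p}+\nu_pf_p+\bar\nu_pf_{\bar p}),\qquad|\nu_p|\leq C\tau_p ,
\]
and $\av{|\pl f|_H^2}=\sum\tau_p|f_p|^2$.

Define a matrix by $M^{k\bar l}\alpha^n=n(n-1)\,\Theta\wedge i\,dz^k\wedge d\bar z^l$. The equation becomes $\log\det M=F-\log\det\alpha$, and $M^{k\bar l}=\delta_{kl}\tr g-g_{l\bar k}=\mu_k\delta_{kl}$ at $x$. Because of the factor $dz^k\wedge d\bar z^l$, the following holds in the whole chart:
\begin{equation}\label{skew}
M^{k\bar l}\text{ contains no derivative of }u\text{ involving }\pl_k\text{ or }\pl_{\bar l}.
\end{equation}
Let $\nabla$ be the Chern connection of the metric $e^{V'}|\cdot|_\alpha^2$ on $(1,0)$-forms, and put
\[
d_p=|\lambda_p|+|\nabla_p\pl u|_\alpha,\qquad S=\sum\tau_pd_p^2 .
\]
Then $u_{k\bar p}=\lambda_p\delta_{kp}+O(R^{10})$ and $|u_{kp}|\leq d_p+CR^{11}$.

\smallskip\noindent\textbf{Step 1: The gradient term.}
Differentiating the equation once and using \eqref{skew}, we get
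\begin{equation}\label{one}
Lu_k=\av Bu_k+O\Big(\sum\tau_p|\lambda_p|+R^{10}\tau\Big).
\end{equation}
The Bochner formula for $\nabla$ reads
\begin{align*}
e^{-V'}LW={}&\sum_p\tau_p\Big(|\nabla_p\pl u|^2+\sum_k|u_{k\bar p}|^2+2\Rea\sum_kV'_pu_{k\bar p}u_{\bar k}\Big)\\
&+2\Rea\sum_ku_{\bar k}Lu_k+|\pl u|^2LV'+O\Big(R^{10}\sum\tau_p|\lambda_p|+\Gamma\tau\Big).
\end{align*}
Since $u_{k\bar p}=\lambda_p\delta_{kp}-Z_{k\bar p}$, we have
\[
\Big|\sum_kV'_pu_{k\bar p}u_{\bar k}\Big|\leq R|\lambda_p||u_p|+C|\sigma||V_p'||\pl u|^2+CR^{14}.
\]
We insert \eqref{one}, apply (W3) to the terms with the factor $|\pl u|^2$, and use the Cauchy--Schwarz inequality. This gives
\[
e^{-V'}LW\geq S/8-CR^2\sum\tau_p|u_p|^2-C'\Gamma\tau .
\]
Fix $\eta$ so that $\eta C'\leq1$. Then
\begin{equation}\label{grad}
L\phi\geq\frac{\eta S}{16\Gamma}+6\sum\tau_p|\phi_p|^2-CR^{-18}\sum\tau_p|u_p|^2-\tau .
\end{equation}

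\smallskip\noindent\textbf{Step 2: The largest eigenvalue.}
Put $\mathcal G=\sum_{k,l}|\pl_1M^{k\bar l}|^2/(\mu_k\mu_l)$. Differentiating the equation twice gives $\sum_k\mu_k^{-1}\pl_1\pl_{\bar1}M^{k\bar k}\geq\mathcal G-CR$. By \eqref{coord} and \eqref{skew},
\[
\pl_1\pl_{\bar1}M^{k\bar k}=(Du_{1\bar1}-\lambda_1B)(H_k)+O\Big(\sum_{p\neq k}d_p+R^{11}\Big).
\]
From \eqref{one} and $Lu=n-\av{\chi-uB}$, we also find $LZ_{1\bar1}=O(\sum\tau_pd_p+R^{11}\tau)$. Therefore
\begin{equation}\label{two}
Lg_{1\bar1}\geq\mathcal G+\av B\lambda_1-C\sum\tau_pd_p-CR^{11}\tau .
\end{equation}

Let $b=R^{-1}+a^2/C_1$. Call a term \emph{negligible} if it is bounded by
\[
\vep\Big(\tau+S/\Gamma+\sum\tau_p(|\phi_p|^2+b|u_p|^2)\Big),
\]
where $\vep\to0$ as $\Lambda,K_0\to\infty$. For instance, $R^2\lambda_1^{-1}\sum\tau_pd_p\leq R^{-7}(n\tau S/\Gamma)^{1/2}$ is negligible. Set $y_p=\pl_pg_{1\bar1}/\lambda_1$. Combining $LQ\leq0$ with \eqref{grad}, \eqref{two}, (W4) and $L\log\alpha_{1\bar1}=O(\tau)$, we obtain
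\begin{equation}\label{main}
\begin{split}
\sum\tau_p|y_p|^2-\frac{\mathcal G}{\lambda_1}\geq{}&\frac{\eta S}{20\Gamma}+\sum\tau_p\Big(5|\phi_p|^2+\frac b2|u_p|^2\Big)\\
&+(C_0-C)\tau+C_0|\sigma|\av{|\pl(V+\psi)|_H}.
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 3: Third order terms.}
The relation $\pl Q=0$ says that $y_p=\pl_p\alpha_{1\bar1}-\phi_p-(V+\psi)_p$. By (W1) and (W2),
\begin{equation}\label{y}
|y_p|\leq|\phi_p|+|a||u_p|+CR,\qquad|y_p|^2\leq3|\phi_p|^2+C'm^2\Gamma .
\end{equation}
Inserting this in \eqref{main} gives $S\leq C'm^2\Gamma^2\tau$. Since $\tau_p\geq\tau/n$ for $p\geq2$,
\[
d:=\sum_{p\geq2}d_p\leq C'm\Gamma\leq C'\lambda_1/\Lambda .
\]
As $S\geq\tau_1\lambda_1^2$, it also follows from \eqref{y} that
\begin{equation}\label{y1}
\tau_1|y_1|^2\leq3\tau_1|\phi_1|^2+C'\Lambda^{-2}S/\Gamma .
\end{equation}

Let $p\geq2$. By \eqref{skew}, $\pl_1M^{1\bar p}$ does not contain $u_{11}$. Using \eqref{coord} and $d\leq\lambda_1$, we see that both $-\pl_1M^{1\bar p}$ and $\pl_pg_{1\bar1}$ equal $u_{1\bar1p}+O(|\sigma|\lambda_1+R^{11})$. Hence
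\[
\frac{\mathcal G}{\lambda_1}\geq\sum_{p\geq2}\frac{\lambda_1}{\mu_1\mu_p}|y_p+e_p|^2,\qquad|e_p|\leq C|\sigma|+CR^{-8}.
\]
Moreover $\mu_1\leq d$ and $|\mu_p-\lambda_1|\leq d$, so that $\lambda_1/(\mu_1\mu_p)\geq(1-Cd/\lambda_1)\tau_p$. It follows that
\[
\sum_{p\geq2}\tau_p|y_p|^2-\frac{\mathcal G}{\lambda_1}\leq
C\sum_{p\geq2}\tau_p\Big(\frac d{\lambda_1}|y_p|^2+R^{-8}|y_p|+|\sigma||y_p|\Big).
\]
The first two terms on the right are negligible, by the first inequality in \eqref{y}. The third is at most $\sum\tau_p|\phi_p|^2+C\tau+C|\sigma|\av{|\pl(V+\psi)|_H}$. Together with \eqref{y1}, this contradicts \eqref{main} when $C_0$ is a large geometric constant and $\Lambda,K_0$ are large enough.

The claim is proved. Since $\psi+\phi$ has bounded oscillation, we conclude that on all of $Y$
\begin{equation}\label{hmw}
e^V|\ddc u|\leq C'K .
\end{equation}

\smallskip\noindent\textbf{Step 4: Conclusion.}
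Suppose that $K\to\infty$ along a sequence of data satisfying the hypotheses with the same constants. Let $x$ now be a maximum point of $W$, and put $\Gamma=|\pl u(x)|^2$ and $R=\Gamma^{1/20}\to\infty$. Take coordinates which are unitary at $x$. By (W1), $e^{V/20}$ is uniformly Lipschitz. So on the ball $|z|\leq R^{-2}$ the bounds in (W1) hold with $2R$, and the oscillations of $V$ and $\log m$ tend to zero. Set
\[
\tilde u(z)=m(x)\,u\big(z/(m(x)\sqrt\Gamma)\big),\qquad|z|\leq R^7 .
\]
These functions and their gradients are uniformly bounded, and $|\pl\tilde u(0)|=1$. By \eqref{hmw}, $\ddc\tilde u$ is bounded too. A subsequence converges in $C^1_{\rm loc}(\mathbb C^n)$ to a nonconstant bounded Lipschitz function.

The rescaled form $g/(m(x)\Gamma)$ equals $\ddc\tilde u+o(1)$. The sum of its $n-1$ smallest eigenvalues lies between $0$ and $e^{F/n}/(m(x)\Gamma)=o(1)$. By stability of viscosity solutions, the limit contradicts (L). Thus $K$ is bounded.
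\end{proof}

\section{Log terminal varieties}\label{sec:klt}

We keep the notation of Theorem~\ref{A} and put $\Omega=\om_G^{n-1}=\rho\,\om^{n-1}$.

\subsection{Geometry near the singular locus}
Let $\pi:Y\to X$ be a log resolution obtained by blow-ups over the singular locus. We identify $X^\reg$ with $Y\setminus E$, where $E=\bigcup E_k$. Choose an integer $q$ with $q(1+d_k)\geq1$ for all $k$. Give $Y$ the orbifold structure of order $q$ along each $E_k$, so that $s_k=y_k^q$ in the uniformizing charts. In these charts $\mu_h$ has bounded density.

Some negative combination of all the $E_k$ is $\pi$-ample. Hence there are $a_k>0$ and metrics on $\mathcal O(E_k)$ such that $\om+\ddc\sum a_k\log|s_k|^2$ extends to a hermitian metric on the manifold $Y$. Set
\[
v=\vep_0\Big(\sum a_k\log|s_k|^2+\vep_1\sum|s_k|^{2/q}\Big)-C\leq0 .
\]
For small $\vep_0,\vep_1>0$, the form $\theta=\ddc v$ extends smoothly to the orbifold, and $\om+\theta$ is an orbifold hermitian metric. Near $E$, $|\pl v|$ is comparable to $\sum|y_k|^{-1}$. Decreasing $\vep_0$, we can therefore assume that $e^{-v}\leq C|\pl v|$ near $E$.

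Let $\alpha=\om+\delta\theta$ and $D=D_\alpha$, and write $p=|\pl v|_H$.

\begin{lem}\label{end}
If $\delta>0$ is small, there is a neighbourhood $U=\{v<-r_0\}$ of $E$ such that on $U\setminus E$, for all hyperplanes $H$,
\[
\Omega(H)\leq Ce^{2v}(1+p^2),\qquad Dv(H)+p^2/2\geq1 .
\]
\end{lem}

\begin{proof}
Embed $X$ locally in $\mathbb C^N$, and let $\varpi$ be a product of differentials of $n-1$ components of $\pi$. Since $\dim\pi(E)\leq n-2$, the restriction of $\varpi$ to $\{y_k=0\}$ is zero. So $\varpi\wedge dy_k/y_k$ is holomorphic. It follows that $\om^{n-1}\wedge i\pl v\wedge\db v\leq C\alpha^n$, that is, $\om^{n-1}(\ker\pl v)\leq C|\pl v|^{-2}$. Now $\om^{n-1}(H)$ is a bounded semipositive hermitian form in the unit conormal of $H$. The sine of the angle between $H$ and $\ker\pl v$ is $p/|\pl v|$. Hence
\begin{equation}\label{tang}
\om^{n-1}(H)\leq C(1+p^2)|\pl v|^{-2},
\end{equation}
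which proves the first inequality.

For $\delta\leq1/2$ we have $\om\leq2\alpha$ and $d\alpha=d\om$. Thus $Dv\geq\tr_H\theta-C_Tp$, with $C_T$ independent of $\delta$. Suppose that the second inequality fails along a sequence of hyperplanes converging to a hyperplane $H$ at a point of $E$. Then $p$ stays bounded, so $\om^{n-1}(H)=0$ by \eqref{tang}. Hence $H$ contains an $\alpha$-unit vector in the kernel of $\om$. On this vector $\theta$ equals $1/\delta$, while $\theta\geq-2\alpha$ in all directions. Along the sequence,
\[
\liminf(Dv+p^2/2)\geq1/\delta-2n-C_T^2/2 .
\]
This is a contradiction for small $\delta$.
\end{proof}

We fix such an $\alpha$, and take $r_0$ so large that $K:=Y\setminus U$ has interior points. For a large $N$, define
\[
w=e^{Nv},\qquad\beta=w^{2/(n-2)}\alpha,\qquad h=e^vw^{-2}.
\]
Let $e^F=(n-1)^n(\mu_h/\alpha^n)^{n-1}$. The function $F$ is bounded above.

\begin{thm}\label{precise}
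If $N$ is large, there are $c>0$ and $\vph\in C^\infty(X^\reg)$ with
\[
\Omega+D_\beta\vph>0,\qquad\det(\Omega+D_\beta\vph)=ce^F,\qquad\vph=O(h).
\]
The constant $c$ is unique, and $\vph$ is unique up to an additive constant.
\end{thm}

The growth condition says that the form $\vph\,\beta^{n-2}$ is $O(e^v)$, so it vanishes along $E$.

\subsection{Approximate equations}
In the orbifold charts, each derivative of $v$ or $F$ is $O(e^{-Cv})$ for some $C$. The same holds for $\rho$. Indeed, $\rho$ is a bounded solution of $\ddc(\rho\om^{n-1})=0$. This linear equation has smooth coefficients, and $\om\geq C^{-1}e^{Cv}\alpha$ by \L ojasiewicz's inequality. Rescaled Schauder estimates on balls whose radius is a large power of $e^v$ give the assertion.

Fix a smooth convex function $\vartheta$ with $\vartheta(r)=r$ for $r\geq1$ and $\vartheta(r)=0$ for $r\leq-1$. Fix also a cut-off $0\leq\zeta\leq1$, equal to $1$ for $r\leq2$ and to $0$ for $r\geq3$. For large $j$, set
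\[
v_j=\vartheta(v+j)-j,\quad\zeta_j=\zeta(v+j),\quad\Omega_j=(1-\zeta_{j+1})\Omega,\quad F_j=(1-\zeta_{j+1})F .
\]
Define $w_j,\beta_j,h_j,p_j$ by replacing $v$ with $v_j$. These data are smooth on the orbifold, and they agree with the original ones outside $\{v<2-j\}$. Choose $C_2\geq4$, independent of $N$, such that $\Lambda_j:=e^{C_2j}$ satisfies $\sup(|\pl v_j|^2+|Dv_j|)=o(\Lambda_j)$. Put
\[
P_j\vph=D_{\beta_j}\vph-\Lambda_j\zeta_jw_j^2\vph\,I,\qquad\Theta_j(\vph)=\Omega_j+P_j\vph .
\]
Domination now says that $P_jf\geq0$ at a nonpositive local minimum of $f$. \emph{All constants below are independent of $j$, which is taken large after they have been chosen.}

A direct computation gives
\[
\Xi_j:=P_j(-h_j)=(2N-1)e^{v_j}(Dv_j+p_j^2)+\Lambda_j\zeta_je^{v_j}.
\]
We use Lemma~\ref{end} where $v\geq2-j$, and the choice of $\Lambda_j$ elsewhere. On $U$ this gives
\begin{equation}\label{Xi}
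\Xi_j\geq\tfrac12e^{v_j}(1+p_j^2+\Lambda_j\zeta_j),\qquad
\Omega_j\leq Ce^{v_j}\Xi_j,\qquad\det\Xi_j\geq C^{-1}e^{-v_j}.
\end{equation}
For the last inequality, note that $\det(1+p^2)=(1+|\pl v|^2)^{n-1}\geq C^{-1}e^{-2(n-1)v}$ and $n\geq3$.

Fix $\kappa>0$ with $-\Omega\leq4\kappa\Xi_j\leq\Omega$ on $K$. Then $\Theta_j(-sh_j)>0$ on $Y$ for $0<s\leq2\kappa$. Let $\bar h$ be the mean of $h$ on $K$. For a constant $0<\kappa'\leq\kappa$ to be fixed below, put $\vph^0=-\kappa'(h_j-\bar h)$. Since $\bar hw_j^2=o(e^{v_j})$ on the support of $\zeta_j$, we have on $U$
\begin{equation}\label{start}
\tfrac12\kappa'\,\Xi_j\leq\Theta_j(\vph^0)\leq(\kappa'+Ce^{v_j})\,\Xi_j .
\end{equation}
For $t\in[0,1]$, let $F^t=(1-t)\log\det\Theta_j(\vph^0)+tF_j$, and consider
\begin{equation}\label{path}
\Theta_j(\vph)>0,\qquad\det\Theta_j(\vph)=ce^{F^t},\qquad\int_K\vph\,\alpha^n=0 .
\end{equation}
At $t=0$, the pair $(\vph^0,1)$ is a solution.

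\subsection{Weighted $L^\infty$-estimate}
\begin{lem}\label{C0}
If $\kappa'$ is small, all smooth solutions of \eqref{path} satisfy
\[
C^{-1}\leq c\leq C,\qquad-C-\kappa h_j\leq\vph\leq Ch_j .
\]
\end{lem}

\begin{proof}
\textbf{Step 1: Sup-$L^1$ comparison.}
Let $M=\max_K\vph\geq0$, and take $C$ with $\Omega_j\leq C\Xi_j$ on $U$. If $\vph-M-Ch_j$ had a positive maximum, it would be attained in $U$. At that point $\Theta_j(\vph)\leq\Omega_j-C\Xi_j\leq0$, which is impossible. Thus $\vph-M\leq Ch_j$.

By (H), $\vph-M$ is bounded in $L^1$ on each compact subset of $X^\reg$. The normalization then bounds $M$. Since $h_j\geq1$, we get $\vph\leq Ch_j$. As in \eqref{cup}, with a cut-off supported in $K$, we also get $c\leq c_+$. Here $c_+$ does not depend on $\kappa'$, because $\Theta_j(\vph^0)\geq\Omega/2$ on $K$. We fix $\kappa'$ so that $c_+(4\kappa'/\kappa)^n<1$.

\smallskip\noindent\textbf{Step 2: Lower bound for $c$.}
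The minimum of $\vph-\vph^0$ is nonpositive. At a minimum point, domination gives $c\geq e^{t(F^0-F_j)}$. Now $F_j\leq C$, and $F^0\geq-C$ by \eqref{Xi} and \eqref{start}.

\smallskip\noindent\textbf{Step 3: Lower bound for $\vph$.}
Let $\Theta_*=\frac12\Theta_j(-\kappa h_j)$. By \eqref{Xi}, \eqref{start} and the choice of $\kappa'$, there is a fixed compact set $K'\subset X^\reg$ outside which $\det\Theta_*>ce^{F^t}$. Choose a cut-off $\xi$ supported in $X^\reg$ and equal to $1$ on $K'$. Choose $\vep$ with $\vep\beta^{n-1}\leq\Theta_*$ on its support.

On $K'$ the density $ce^{F^t}$ is bounded. By Step~1, the set $K'\cap\{\vph\leq-M'\}$ has volume $O(1/M')$. We apply Lemma~\ref{sub} on the manifold $Y$, with a hermitian metric equal to $\beta$ near $\operatorname{supp}\xi$. For a uniform $M'$, it gives $0\leq\psi\leq1$ such that
\[
\Theta_j(-\kappa h_j+\psi)\geq\Theta_*\ \text{ on }Y,\qquad
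\det\Theta_j(-\kappa h_j+\psi)>ce^{F^t}\ \text{ on }\{\vph\leq-M'\}.
\]
If the minimum of $\vph+\kappa h_j-\psi$ were less than $-M'-1$, it would be attained in $\{\vph\leq-M'\}$. This contradicts domination.
\end{proof}

\subsection{Higher order estimates}
\begin{lem}\label{C2}
If $N$ is large, all smooth solutions of \eqref{path} satisfy $|\ddc(w_j\vph)|\leq Cw_j^{-40n}$.
\end{lem}

\begin{proof}
We drop the index $j$ from $v,w,h,p,\zeta,\Lambda$. Put $u=w\vph$. The Leibniz rule gives $D_{\beta_j}\vph=wDu-uDw$. Hence $\Theta:=\Theta_j(\vph)/w$ has the form \eqref{eq}, with $\sigma=\db\alpha^{n-2}$ and
\[
\chi=\Omega_j/w,\qquad B=NDv+N^2p^2+\Lambda\zeta,\qquad\det\Theta=ce^{F^t}w^{-n}.
\]
We apply Theorem~\ref{W} with $m=w$ and $V=40n\log w$, so that $R=C_1w^{-2n}$. The constant $C_0$ does not depend on $N$.

The quantities $\Omega_j$, $B$, $e^{F^t}$, and the required derivatives of $v,\Omega_j,B,F^t$, are $O(e^{-Cv})$ with an exponent $C$ independent of $N$. For $F^0$ this uses the lower bound in \eqref{start}. Also $m|u|=w^2|\vph|$ is bounded by Lemma~\ref{C0}. So (W1) holds for $N$ large and a suitable $C_1$.

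The functions $V$ and $V'$ are fixed positive multiples of $Nv$, and $Dv\geq1-p^2/2$ on the part of $U$ where $\zeta<1$. Therefore, for large $N$,
\begin{equation}\label{kill}
DV+B-C_0|\sigma||\pl V|_H\geq\tfrac12(N+N^2p^2+\Lambda\zeta)\quad\text{on }U.
\end{equation}
The same holds with $(V',2B)$ in place of $(V,B)$. On $K$ both expressions are bounded, so (W3) follows. We now fix $N\geq8(C_0+1)$ large enough for the above.

By Lemma~\ref{C0}, the function $\ell=\vph+2\kappa h+C$ satisfies $1+\kappa h\leq\ell\leq C'h$ for suitable positive constants. We have $w^{-2}\Theta_j(-2\kappa h)\geq c_0(1+p^2)$ on $Y$ for some $c_0>0$. From $P_j(\vph+2\kappa h)=w\Theta-\Theta_j(-2\kappa h)$ we deduce
\[
D\ell\leq\Theta/w-c_0(1+p^2)+\Lambda\zeta\ell+2Np|\pl\ell|_H .
\]
If $G'<0<G''$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{GG}
\begin{split}
DG(\ell)-C_0|\sigma||\pl G(\ell)|_H\geq{}&\tfrac12G''|\pl\ell|_H^2+\Big(c_0|G'|-C\frac{G'^2}{G''}\Big)(1+p^2)\\
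&-|G'|(\Theta/w+\Lambda\zeta\ell).
\end{split}
\end{equation}
Take $\psi=G(\ell)$, where $G=G_1+G_2$, $G_1(\ell)=A'e^{-A\ell}$ and $G_2(\ell)=\vep/\ell$. We apply \eqref{GG} to $G_1$ and to $G_2$, and choose the constants in this order:
\begin{itemize}
\item $A$ so large that the coefficient of $1+p^2$ for $G_1$ is at least $c_0|G_1'|/2$;
\item $\vep$ so small that this coefficient for $G_2$ is at least $-1$;
\item $A'$ so large that $c_0|G_1'|/2$ dominates the remaining bounded terms on $K$, where $\ell$ is bounded.
\end{itemize}
For large $j$ we have $|G'|\ell\leq1/2$ on the support of $\zeta$, because $\ell\geq\kappa h$. Adding \eqref{kill}, we obtain on all of $Y$
\[
D(V+\psi)+B-C_0|\sigma||\pl(V+\psi)|_H\geq C_0+p^2+\tfrac12G''|\pl\ell|_H^2-|G'|\Theta/w .
\]

Put $a=G'/w$. We have $\pl\ell=w^{-1}\pl u+O(h)\pl v$ and $|G'|\leq Ch^{-2}\leq Cw^2$, which gives (W2). Since $G''h^2$ is bounded, for a small uniform $\vep'>0$
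\[
p^2+\tfrac12G''|\pl\ell|_H^2\geq\vep'G''w^{-2}|\pl u|_H^2 .
\]
Finally $G'^2\leq CG''$ and $G''\geq2\vep\ell^{-3}\geq C^{-1}w^6$. Thus $G''w^{-2}\geq C^{-1}(a^2+w^4)$. As $\av\Theta=n$, (W4) holds for $C_1$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{precise}]
Fix a large $j$. By Lemmas~\ref{C0} and~\ref{C2} and (EK), the set of $t$ for which \eqref{path} has a smooth solution is closed.

The linearization $\mathcal L$ of $\log\det\Theta_j$ is elliptic, and its zeroth order coefficient is nonpositive and not identically zero. So $\mathcal L$ is invertible between the orbifold H\"older spaces, and $\mathcal L^{-1}1<0$. Hence $(f,s)\mapsto(\mathcal Lf-s,\int_Kf\alpha^n)$ is invertible, and the set is also open.

Let $(\vph_j,c_j)$ be a solution at $t=1$. On each compact subset of $X^\reg$, the equation is independent of $j$ for large $j$. The same estimates give a subsequence converging in $C^\infty_{\rm loc}(X^\reg)$ to a solution with $\vph=O(h)$ and $c>0$.

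For uniqueness, let $b=-e^{3v/4}w^{-2}$. Then $h=o(|b|)$, and $D_\beta b\geq e^{3v/4}(1+p^2/4)$ on $U$ by Lemma~\ref{end}. The determinant of this form tends to infinity at $E$, so Lemma~\ref{uniq} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Define $\tom$ by $\tom^{n-1}=\Omega+D_\beta\vph$. It is Gauduchon, and (1) follows from \eqref{det}. The function $f=w^2\vph$ is $O(e^v)$, so
\[
\gamma=\tfrac i2(\db f-2Nf\,\db v)\wedge\alpha^{n-2}
\]
is a current on the orbifold $Y$. The current $T=\Omega+\pl\gamma+\overline{\pl\gamma}$ equals $\tom^{n-1}$ outside $E$. The first and second derivatives of $\zeta_j$ are $O(|\pl v|)$ and $O(|\pl v|^2)$. For a smooth $(1,1)$-form $\eta$, it follows that
\[
|T(\zeta_j\eta)|\leq C_\eta\int_{\{v\leq3-j\}}(1+e^v|\pl v|^2)\,\alpha^n\longrightarrow0,
\]
since $e^v|y_k|^{-2}$ is integrable. Therefore $T(\eta)=\lim\int(1-\zeta_j)\tom^{n-1}\wedge\eta$. Taking $\eta=\alpha$ shows that $\tom^{n-1}$ has finite mass, and $T$ is then its trivial extension. Pushing forward to the manifold $Y$, and then to $X$, gives (2).\qed

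\section{Conifold transitions}\label{sec:conifold}

\begin{proof}[Proof of Theorem~\ref{C}]
Near a node, $X_t=\{z_0^2+\dots+z_n^2=\epsilon(t)\}$ with $\epsilon$ holomorphic. Let $0<r\leq1$ be smooth away from $\{z=0\}$ and equal to $|z|$ near the nodes. The form $\Upsilon_t$ is a unit times the Poincar\'e residue, so $f_t=\mu_t/\om_t^n$ is comparable to $r^{-2}$. By \eqref{vol}, $f_t$ is bounded in $L^p$ for $n-1<p<n$. Normalize $\int\vph_t\om_t^n=0$. Theorem~\ref{B} then bounds $\vph_t$ and $c_t^{\pm1}$.

Set $\alpha=r^{-2}\om_t$. Dilating by $1/r$ around a point near a node produces a piece of $\{\sum z_k^2=\epsilon'\}$, with $|\epsilon'|\leq1$, near the unit sphere. So $(X_t,\alpha)$ has charts with bounds independent of $t$. In these charts, $\rho_t$ is bounded in $C^\infty$ by Schauder estimates. The form $\Theta=r^{4-2n}\tom_t^{n-1}$ satisfies \eqref{eq} with
\[
u=\vph_t,\qquad\chi=\rho_tr^2\alpha^{n-1},\qquad B=0,\qquad\sigma=r^{4-2n}\db\om_t^{n-2}.
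\]
Here $\sigma$ and its derivatives are $O(r)$, $e^F$ is comparable to $r^2$, and the derivatives of $F$ are bounded.

Take $m=1$ and $V=N\log r^2$, so that (W1) holds. Since $n\geq3$, every hyperplane $H$ near a node contains a vector orthogonal to $z$. Hence $\tr_H\ddc\log|z|^2\geq C^{-1}$. On a fixed neighbourhood $U$ of the nodes, and for $N$ large,
\[
DV-C_0|\sigma||\pl V|_H\geq N(C^{-1}-Cr)\geq C_0 .
\]
The left side is bounded outside $U$, which gives (W3). Let $\psi=A'e^{-Au}$ and $a=-A\psi$, so that (W2) holds. We have
\[
D\psi-C_0|\sigma||\pl\psi|_H\geq\tfrac12A^2\psi|\pl u|_H^2+(A/C-C)r^2\psi-A\psi\,\Theta .
\]
Choosing first $A$ and then $A'$ large gives (W4).

By Theorem~\ref{W} and (EK), $\vph_t$ is bounded in $C^\infty_{\rm loc}(X_0^\reg)$. Any limit of $\rho_t$ is a bounded Gauduchon factor of $\om_0$ with integral one. Such a factor is unique \cite[Theorem 1.3]{CZ}. So all subsequential limits of $(\vph_t,c_t)$ are bounded smooth solutions of the same equation on $X_0^\reg$.

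Near the nodes, $D_{\om_0}\log r^2\geq C^{-1}r^{-2}\om_0^{n-1}$. Its determinant with respect to $\om_0$ is at least $C^{-1}r^{-2n}$, whereas $f_0^{n-1}\leq Cr^{2-2n}$. Lemma~\ref{uniq}, with $b=\log r^2$, shows that the bounded solution is unique up to an additive constant. Hence the whole family $\tom_t$ converges.
\end{proof}

\end{document}
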